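\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=25mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{remark*}{Remark}
\newcommand\R{\mathbb R}
\newcommand\T{\mathbb T}
\newcommand\E{\mathbb E}
\newcommand\bE{\mathbf E}
\newcommand\cC{\mathcal C}
\newcommand\cD{\mathcal D}
\newcommand\cF{\mathcal F}
\newcommand\cN{\mathcal N}
\newcommand\cR{\mathcal R}
\newcommand\cX{\mathcal X}
\newcommand\cY{\mathcal Y}
\newcommand\dg{\delta\gamma}
\newcommand\HS{\mathrm{HS}}
\newcommand\no[1]{{:}#1{:}}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\dv{div}
\DeclareMathOperator\vac{vac}
\DeclareMathOperator\re{Re}

\begin{document}
\title{Two-term asymptotics of the ground state energy of the interacting electron gas on symmetric polytopes}
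\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the surface energy of the three-dimensional electron gas with Coulomb interaction and hard walls to first order in the coupling, with the thermodynamic limit taken \emph{before} the high-density limit. The coefficient is the surface exchange energy of the free gas, previously derived only in the opposite order of limits. The bulk term in our expansion is the exact energy density of jellium, including all correlations, and is never computed.
\end{abstract}

\section{Introduction and main results}

We first fix the model. Let $\Omega\subset\R^3$ be a strictly tessellating polyhedron: its images under the group generated by the reflections in its faces are pairwise disjoint. Rectangular boxes are examples. Put $\Omega_\lambda=\lambda\Omega$, and let $h=-\Delta-1$ act on $L^2(\Omega_\lambda;\mathbb C^2)$ with Dirichlet boundary conditions. The free gas with Fermi momentum $1$ is the projection $P=\mathbf 1(h\le0)$. It has $N_\lambda=\tr P$ electrons and a density $b$, which is close to $\bar\rho=1/(3\pi^2)$ away from the wall. We study the fermionic ground state energy $\mathcal E_g(\lambda)$ of
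\begin{equation}\label{H}
\sum_{i=1}^{N_\lambda}-\Delta_i+g\Big(\sum_{i<j}\frac1{|x_i-x_j|}-\sum_i\int\frac{b(y)\,dy}{|x_i-y|}+\frac12\iint\frac{b(x)b(y)}{|x-y|}\,dx\,dy\Big).
\end{equation}
Up to scaling, this is the electron gas with Fermi momentum $2/g$ in atomic units, so small $g$ means high density. The background $b$ cancels the Hartree energy of the free gas, and first-order perturbation theory leaves only the exchange energy. Carvalho Corso \cite[Theorem 1.1 and Section 4.2]{C}, extending his work with Friesecke on boxes \cite{CF}, proved that
\begin{equation}\label{free}
-\frac12\iint\frac{|P(x,y)|^2}{|x-y|}=-\frac{|\Omega_\lambda|}{4\pi^3}+\sigma_x|\partial\Omega_\lambda|+o(\lambda^2),\qquad \sigma_x=\frac{1+2\log2}{24\pi^2}.
\end{equation}

Formula \eqref{free} describes \eqref{H} when $g\to0$ at fixed $\lambda$. At fixed density it gives no information, because the neglected correlation energy grows like $\lambda^3$. Our main result is that the limits can be exchanged.

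\begin{theorem}[Surface energy of the interacting gas]\label{main}
There are $g_0,C>0$, depending only on $\Omega$, such that for $0<g<g_0$,
\[
\limsup_{\lambda\to\infty}\left|\frac{\mathcal E_g(\lambda)-\mathcal E_0(\lambda)-e_{xc}(g)|\Omega_\lambda|}{|\partial\Omega_\lambda|}-\sigma_x\,g\right|\le\frac{C\,g}{|\log g|^{1/8}},
\]
where $e_{xc}(g)$ does not depend on $\Omega$.
\end{theorem}

The second theorem identifies $e_{xc}(g)$ as the exact exchange-correlation energy density of jellium. It also gives the sharp rate of convergence in the thermodynamic limit of Lieb and Narnhofer \cite{LN} at high density.

\begin{theorem}[Uniform background]\label{jel}
For $\bar\rho|\Omega_\lambda|\in\mathbb N$, let $\mathcal E_g^{\rm Jel}(\lambda)$ be the energy obtained by replacing $b$ with $\bar\rho\mathbf 1_{\Omega_\lambda}$ and $N_\lambda$ with $\bar\rho|\Omega_\lambda|$ in \eqref{H}. Then for $0<g<g_0$,
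\[
\limsup_{\lambda\to\infty}\left|\frac{\mathcal E^{\rm Jel}_g(\lambda)-(\frac35\bar\rho+e_{xc}(g))|\Omega_\lambda|}{|\partial\Omega_\lambda|}-\frac1{16\pi}\right|\le Cg^{1/500}.
\]
\end{theorem}

\begin{remark*}[On the remainders]
We do not show that these quotients converge at fixed $g$. The theorems locate all their limit points. The exponents $1/8$ and $1/500$ are not expected to be optimal.
\end{remark*}

\textit{Applications to DFT.} In \cite{CF,C}, an integral constraint on generalized gradient approximations is obtained by requiring that they reproduce $\sigma_x$ on the density $b$. By Theorem \ref{main}, this is also the condition for reproducing the surface energy of the macroscopic interacting system to first order in $g$.

\textit{Proof strategy.} We transplant low-energy states between $\Omega_\lambda$ and a large torus, in both directions, at a cost $o(g)$ per unit area. Cutting a Fermi sea over a length $\ell$ costs $1/\ell$ and destroys a correlation energy $\ell g^2|\log g|$. The sum exceeds $g$ for every $\ell$, so a plain cut fails. We therefore cut the modes near the Fermi surface over a length $\ell\gg1/g$, and all other modes over a length $\ell'\ll1/g$.

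This disturbs local neutrality, and most of the work goes into repairing it. First, we show that the gas screens a stray charge near the wall at a small price (Proposition \ref{screen}). This rests on a bound for the potential that is uniform in the volume (Proposition \ref{unif}). Second, if the cutoff in energy varies slowly on a logarithmic scale, the stray charge gains a factor $1/|\log g|$ (Lemma \ref{neutral}). This is enough to overcome the logarithm in the correlation energy.

\textit{Related works.} The hard-wall model of a metal surface is due to Bardeen \cite{B}. For its exchange and correlation energies in the physics literature, see \cite{HJ,LP}. The rigorous results on the thermodynamic limit of quantum jellium that we know of concern the volume term: its existence \cite{LN}, its exchange correction \cite{GS}, and its equality with the uniform electron gas energy \cite{Cs}. Correlation energies have been derived on the torus in mean-field scaling \cite{HPR,BNPSS,CHN}, and as an upper bound in the thermodynamic limit for regular interactions \cite{BLPS}. Boundary corrections for one-dimensional lattice fermions are studied in \cite{A}.

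We use several known ideas. Particle-hole estimates and patches on the Fermi surface come from \cite{HPR,BNPSS,CHN}, and the kinetic energy relative to a Fermi sea from \cite{FLLS}. Trial electric fields are the basis of screening in classical Coulomb gases \cite{AS}. Our trial states are a variant of localization in Fock space, as used in \cite{HLS}.

\textit{Structure of the paper.} Section \ref{s2} introduces the trial states and an auxiliary family of Hamiltonians. Section \ref{s3} bounds the potential, and Section \ref{s4} contains the estimates near the wall. The theorems are proved in Section \ref{s5}. We work with a variable particle number and fix it in Appendix \ref{app}.

\subsection*{Notation}
We take $g$ small and then $\lambda$ large depending on $g$. Constants in $\lesssim$ and $O(\cdot)$ are independent of $g$ and of the volume. In Sections \ref{s3} and \ref{s4}, $o(1)$ refers to $g\to0$. Sums over spin are implicit, also in \eqref{free}. We write $f_x=f(x)$, $\bar f=\sqrt{1-f^2}$ for cutoff functions, and $\langle z\rangle=1+|z|$. Set
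\[
\Lambda=\log(1/g),\qquad X=g^2\Lambda,\qquad R=g^{-0.495},\qquad r=(8\pi g)^{-1/2}.
\]
A quantity is \emph{negligible} if it is $O(g^{1+\epsilon}\lambda^2)$ for some fixed $\epsilon>0$.

Fix a radial probability density $\varphi_1$ supported in the unit ball, with $\sqrt{\varphi_1}$ smooth and positive at $0$. Put $\varphi_\rho=\rho^{-3}\varphi_1(\cdot/\rho)$, $v=1/|x|$ and $u_\rho=v-\varphi_\rho*\varphi_\rho*v$. By Newton's theorem, $u_\rho\ge0$ is supported in $|x|\le2\rho$. Also $\hat u_\rho\ge0$. We abbreviate $\varphi=\varphi_R$, $u=u_R$ and $v_R=v-u$.

\section{Free gas and trial states on symmetric polytopes}\label{s2}

From now on, $D$ is either $\Omega_\lambda$ or a cubic torus $\T\supset\Omega_\lambda$ whose side $L$ is large depending on $g$ and $\lambda$. The objects $h,P,b$ refer to $D$. The torus has no wall, but in both cases $d(x)=\operatorname{dist}(x,\partial\Omega_\lambda)$. Wave functions are extended to $\R^3$ by odd reflection or by periodicity. They are then periodic under a lattice, and $\kappa(h)$ is the Fourier multiplier $\kappa(k^2-1)$. For $D=\Omega_\lambda$, electrostatics is done in $\R^3$, with charges extended by zero.

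Let $P_0$ be the kernel of $\mathbf 1(|k|\le1)$ on $\R^3$. It is $O(\langle z\rangle^{-2})$, as are its derivatives. By \cite[Theorems 1.4 and 1.5, Lemma 4.1]{C},
\begin{equation}\label{images}
P(x,y)=\sum_\sigma\det\sigma\,P_0(x-\sigma y)+O(\lambda^{-3/2}),
\end{equation}
also for derivatives. The sum has boundedly many terms, which are reflections for $\Omega_\lambda$ and translations for $\T$. For $\Omega_\lambda$, the remainder has $L^2$ norm $O(\lambda)$, and $|x-\sigma y|\gtrsim|x-y|+d(x)$ if $\sigma\ne\mathrm{id}$. Integrating over the Fermi energy extends \eqref{images} to compactly supported functions of $h$ of bounded variation. In particular, if $hf_a=e_af_a$ is an orthonormal eigenbasis and $g^{10}\le\delta\le1$, then
\begin{equation}\label{shell}
\sum_{|e_a|\le\delta}\big(|f_a(x)|^2+|\nabla f_a(x)|^2\big)\lesssim\delta,\qquad\int_{|x-y|>1/\delta}|P(x,y)|^2dy\lesssim\delta.
\end{equation}
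For the second bound, smooth $\mathbf 1(h\le0)$ at scale $\delta$. Apply the first bound to the error, and Plancherel's theorem to the second moment of the smooth part.

\subsection*{Mixing}
We represent mixed states by vectors $\Psi$ in a larger space. Write $\E$ for the expectation, $\psi$ for the Fermi field, $\gamma$ for the one-body density matrix and $\rho_\gamma$ for its density. Put $\hat\rho=\sum_i\delta_{x_i}$ and $n=\hat\rho-b$.

If $\psi_1,\psi_2,\dots$ are independent Fermi fields and $\sum C_iC_i^*=1$, then $\psi'=\sum C_i\psi_i$ is a Fermi field. A product of gauge-invariant states thus gives a trial state with $\gamma'=\sum C_i\gamma_iC_i^*$. Suppose that $\psi'=c\psi+\bar c\tilde\psi$, where $c$ is a function and $\tilde\psi$ is in a quasi-free state $\tilde\gamma$. With $\tilde n=\rho_{\tilde\gamma}-b$ and $n^c=c^2n+\bar c^2\tilde n$, Wick's rule gives
\begin{equation}\label{mix}
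\E'n_xn_y=\E n^c_xn^c_y+\delta(x-y)(c^2\bar c^2\rho_\gamma+\bar c^2\rho_{\tilde\gamma})-2(c\bar c)_x(c\bar c)_y\re\gamma\overline{\tilde\gamma}-\bar c_x^2\bar c_y^2|\tilde\gamma|^2,
\end{equation}
where all kernels are evaluated at $(x,y)$.

\subsection*{Relaxed Hamiltonians}
Let $a_D=0$ for $\Omega_\lambda$ and $a_D=1/L$ for $\T$. For a function $a_D\le a\le1/\Lambda$, let $G_a=4\pi(-\Delta+4\pi ga)^{-1}$, so that $0\le G_a(x,y)\lesssim1/|x-y|$. Define
\begin{equation}\label{thomson}
\cD_a(f)=\frac g2\langle f,G_af\rangle=\min\Big\{2\pi g\int|\bE|^2+\frac12\int\frac{|\nu|^2}a:\ f=\dv\bE+\nu\Big\}.
\end{equation}
Thus a charge $\nu$ may be discarded at the price $|\nu|^2/2a$. The formula also holds for Hilbert-space-valued $f$. On Fock space, set
\[
H_a=\sum_ih_i+\frac g2\iint_{x\ne y}u(x-y)n_xn_y+\cD_a(\varphi*n)-\frac g2v_R(0)N .
\]
For $D=\Omega_\lambda$ and $a=0$, this is \eqref{H} minus $N$, with $N$ variable. Ground states exist, since the energy of the $N$-particle sector tends to infinity with $N$. We take them with fixed $N$. Let $E_a$ be the ground state energy and $E(D)=E_{a_D}$. The potential $\phi=gG_a(\varphi*n)$ is a function of the configuration, and
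\[
-\Delta\phi=4\pi g(\varphi*n-a\phi).
\]
The minimizer in \eqref{thomson} is $\bE=-\nabla\phi/4\pi g$, $\nu=a\phi$. By the Hellmann--Feynman theorem, for almost every $t$,
\begin{equation}\label{HF}
\partial_tE_{a+ta'}=-\frac12\int a'\,\E\phi^2 .
\end{equation}

\section{Uniform estimates of the potential}\label{s3}

In this section we control the moments of $\phi$ and of $\varrho=\varphi*\hat\rho$. Write $[f]_m=\sup_x(\E|f(x)|^m)^{1/m}$.

\begin{proposition}[Moment bounds]\label{unif}
For each $m<\infty$ and small $g$, ground states of $H_a$ satisfy $[\varrho]_m\lesssim1$ and $[\phi]_m\lesssim g^{1/500}$. This remains true for any background with $0\le b\lesssim1$ and $|b-\bar\rho|\lesssim d^{-2}+\lambda^{-3/2}$ on $D$.
\end{proposition}

\begin{proof}
We may take $m\ge4$. All moments are finite in finite volume. With $\nabla_X$ the gradient in all particle positions, $\langle F\Psi,(H_a-E_a)F\Psi\rangle=\E|\nabla_XF|^2$ for real Lipschitz $F$. We begin with four inequalities.

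The first electron contributes at least $\varphi*\phi(x_1)-1$ to the potential energy, and the others have energy at least $E_a$. So if $F$ is symmetric in $x_2,\dots,x_N$, then
\begin{equation}\label{rem}
\|\nabla_1F\Psi\|^2+\E F^2(\varphi*\phi(x_1)-2)\le\E|\nabla_XF|^2 .
\end{equation}
We always sum this inequality over the choice of the first electron.

Next let $\rho\in\{R,r\}$, $\zeta=\varphi_\rho(\cdot-x)$ and $\varrho_\rho=\rho^{-3}\hat\rho(B(x,4\rho))$. If $B(x,\rho)\subset D$, $\mu\ge\bar\rho/2$ and $F$ is symmetric, then
\begin{equation}\label{ins}
-\E F^2\!\int(\varphi*\phi)\zeta\Big(1-\frac{\hat\rho}\mu\Big)\le\E|\nabla_XF|^2+\E F^2\Big[\frac{\mathfrak t(\mu)}\mu+Cg^{0.01}(1+\varrho_\rho)\Big(1+\frac{\varrho_\rho}\mu\Big)\Big].
\end{equation}
Here $\mathfrak t(\mu)\lesssim\min\{(\mu-\bar\rho)^2,\mu^{5/3}\}$ is the energy density of $h$ in the homogeneous Fermi sea of density $\mu$, minus its minimum over $\mu$. To prove \eqref{ins}, mix $F\Psi$ with this sea, using $\bar c^2=\zeta/\mu$. The IMS formula and $\gamma\le1$ bound the change of kinetic energy by $\mathfrak t(\mu)/\mu+C\rho^{-2}(1+\varrho_\rho/\mu)$. The last two terms of \eqref{mix} lower the energy, because the interaction is positive definite. The short-range energy rises by at most $CgR^2(1+\varrho_\rho)$. The long-range energy changes by the term linear in $\phi$, up to $CgR^{-1}(1+\varrho_\rho/\mu)^2$.

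Let $Y=e^{-|x|/r}/(4\pi r^2|x|)$, so that $Y*Y=e^{-|x|/r}/(8\pi r^3)$. Put $\cN=Y*Y*\hat\rho$ and $\phi^\pm=Y*Y*\phi_\pm$. These functions change by bounded factors over distances $O(r)$. Iterating the equation $\phi=Y*[\frac12\varphi*n+(1-\frac a2)\phi]$ once gives
\begin{equation}\label{comp}
C^{-1}(\cN+\phi^+)-\phi^--C\le\phi\le C(Y*\varrho+\cN+\phi^+),\qquad Y*\phi_+\lesssim\cN+\phi^+.
\end{equation}
Finally, $G_a\lesssim1/|x-y|$ and Caccioppoli's inequality give $\int_{|y-x|>R}|\nabla_yG_a|^2\lesssim1/R$. Hence $\sum_Q\sup_Q|\nabla\varphi*G_a(x,\cdot)|^2\lesssim R^{-4}$, where $Q$ runs over a grid of cubes of side $R$. Since $r^3\le R^4$,
\begin{equation}\label{grad}
[\,|\nabla_X\phi|^2]_m\lesssim g^2[\cN]_m,\qquad|\nabla_X\cN|^2\lesssim\cN .
\end{equation}
The first bound passes to spatial averages of $\phi$ and $\phi_\pm$.

\emph{Step 1: the negative part.} Let $\mathfrak m=1+[\phi_-]_m$ and $\rho=r$. Use \eqref{rem} with $F^2=\zeta(x_1)(1+\cN(x))^{m-2}$. By \eqref{comp},
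\[
\E\,\hat\rho(\zeta)(1+\cN)^{m-1}\lesssim\E(1+\cN)^{m-1}(1+\phi^-).
\]
As $\hat\rho(\zeta)\lesssim\cN$ and $[\cN]_m\lesssim[\hat\rho(\zeta)]_m$, this gives $[\cN]_m\lesssim\mathfrak m$.

Let $B(x,r)\subset D$ and $\Phi=\int\zeta\,\varphi*\phi$. Let $f$ rise smoothly from $0$ to $1$ on $[1,2]$. For a large constant $A$ and $t\ge t_A$, use \eqref{ins} with $\mu=A^2t$ and $F=f(-\Phi/t)(1-f(\cN/At))$. Since $\phi_-\le\phi^-+C$, we obtain
\[
t\,\E F^2\lesssim\E\,\mathbf 1_{\Phi\le-t}\Big(\frac{1+\phi^-}A+\frac{|\nabla_X\Phi|^2+|\nabla_X\cN|^2}{t^2}\Big).
\]
Integration against $t^{m-2}dt$ yields $\E\Phi_-^m\lesssim\mathfrak m^m/A+C_A$. Newton's theorem gives $\phi(x)\ge\Phi-C-C\Lambda^{-1}Y*\phi_+(x)$. On the event $\phi(x)<0$, \eqref{comp} gives $Y*\phi_+\lesssim1+\phi^-$. Thus $\|\phi_-(x)\|_m\le\eta\mathfrak m+C_\eta$ at such points $x$, for any fixed $\eta>0$.

By Kato's inequality, $\Delta\phi_-\ge-Cg$, and $\phi_-$ is subharmonic outside the $R$-neighbourhood $D^R$ of $D$. So $\|\phi_-\|_m$ has its maximum at some $x_*\in D^R$. The points just treated fill a fixed fraction of $B(x_*,Cr)$. The mean value inequality on this ball gives $\mathfrak m\lesssim1$.

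\emph{Step 2: the density.} Use \eqref{rem} with $F=\varphi(x_1-x)^{1/2}f(\varrho(x)/t)$ and $t\ge1$. By the Pauli principle, the kinetic term is at least $\E f^2(\theta\varrho-C\theta^{5/2})$ for all $\theta>0$. Taking $\theta$ a small multiple of $t^{2/3}$ gives
\[
t^{2/3}\E\,\mathbf 1_{\varrho\ge2t}\,\varrho\lesssim\E\,\mathbf 1_{\varrho\ge t}\,\varrho_R(1+\phi^-).
\]
Integrating against $t^{m-8/3}dt$ and using Step 1, we find $[\varrho]_m^m\lesssim1+[\varrho]_m^{m-2/3}$. Hence $[\varrho]_m\lesssim1$.

\emph{Step 3: the positive part.} Use \eqref{rem} with $\rho=r$ and $F^2=\zeta(x_1)(1+\phi^+(x))^{m-1}$. By \eqref{comp}, \eqref{grad} and H\"older's inequality, $Z=\sup_x\E\hat\rho(\zeta)(1+\phi^+)^m$ satisfies $Z\lesssim Z^{1-1/m}$. With $S_i=\sup_{B(x_i,R)}\phi_+$, \eqref{comp} and Step 2 now give
\[
\E\sum_{x_i\in B(x,r)}S_i^m\lesssim r^3\quad\text{for all }x\text{ and }m.
\]
To pass from the electrons to a fixed point $x\in D^R$, we use a barrier. On the torus, take $\mathcal M(y)=1+\eta|y-x|^2/r^2$ on $\R^3$. On $\Omega_\lambda$, take
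\[
\mathcal M(y)=C+\eta r^{-\theta}\int_{z\in D,\ d(z)\ge2R,\ |z-x|\ge r}|z-x|^{\theta-2}\Big(\frac1{|z-x|}-\frac1{|z-y|}\Big)dz .
\]
Let $t=\min(|y-x|,\lambda)$. By convexity of $D$, the first term integrated over $|z-x|<2|y-x|$ is at least $(C^{-1}t^\theta-Cr^\theta)/\theta$. Everything else is at least $-Ct^\theta$. So for small fixed $\theta$ and $\eta$, we have $\mathcal M\gtrsim\langle t/r\rangle^\theta$ and $\Delta\mathcal M\le4\pi g\,\varphi*b$.

Where $\phi-\mathcal M$ is positive, it is subharmonic outside the balls $B(x_i,R)$. Therefore
\[
\phi(x)\le C+\max_i\big(S_i-C^{-1}\langle(x_i-x)/r\rangle^\theta\big)_+ .
\]
The moment bound of order $m+4/\theta$ gives $\E\phi_+(x)^m\lesssim r^3$, and subharmonicity extends this to $x\notin D^R$. Since $m$ is arbitrary, $[\phi]_m\lesssim_\epsilon g^{-\epsilon}$ for all $\epsilon>0$.

\emph{Step 4: smallness.} Differentiate the equation preceding \eqref{comp}. The oscillation of $\phi$ on $B(x,2R)$ then has moments $O(g^{-\epsilon}R/r)=O(g^{0.005-\epsilon})$. Let $t=g^{0.002}$ and $G=(\pm\phi(x)-t)_+$. For $x\in D$ at distance at least $2R$ from the wall, use \eqref{ins} with $\rho=R$, $\mu=\bar\rho\mp\eta t$ and $F^2=G^{m-1}/|\phi(x)|$, where $\eta$ is a small constant.

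Outside an event of probability $O(g^\infty)$, the oscillation and the last term in \eqref{ins} are $o(t^2)$, while $|\nabla_X\phi|^2\le g$ and $|\phi|\le g^{-\epsilon}$. Since $\mathfrak t(\mu)\lesssim\eta^2t^2$ and $|\varphi*b-\bar\rho|\lesssim R^{-2}$, it follows that
\[
\mp\E\,G^{m-1}\varphi*n\ge C^{-1}tg^\epsilon\,\E G^m-Ct^{m+2}.
\]
The function $z=\E G^m$ satisfies $\Delta z\ge\mp4\pi gm\,\E G^{m-1}\varphi*n$. This is at least $-Cgz^{1-1/m}$ within $2R$ of the wall, and it vanishes outside $D^R$. Green's formula on the ball of radius $r$ around a maximum point gives
\[
tg^\epsilon\max z\lesssim t^{m+2}+(R/r)(\max z)^{1-1/m}.
\]
Hence $\max z\lesssim t^m$.
\end{proof}

\section{Energy estimates near the wall}\label{s4}

We now estimate the state in a layer of thickness $\ell\in[g^{-1},g^{-5/4}]$. Let
\[
w=\big(1+(\varphi_\ell*(d/\ell-3)_+)^2\big)^{-4},\qquad|w|=\int_Dw\asymp\int_D\sqrt w\asymp\ell\lambda^2,\qquad\|f\|_w^2=\E\int w|f|^2 .
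\]
Then $w=1$ for $d\le2\ell$, $|\partial^\mu w|\lesssim w\ell^{-|\mu|}$, and $\bar w$ is smooth at scale $\ell$. For $D=\Omega_\lambda$, we extend $w$ evenly when it multiplies wave functions, and by $1$ in electrostatic integrals. On the torus we also allow the weight $w=1$. Fourier multipliers that are smooth at scale $g$, including vector-valued ones, are bounded on $L^2(w^\theta)$ for fixed $\theta$. This follows by splitting their kernels dyadically.

\subsection{Particles and holes}

Let $\delta_j=2^jg$ for $0\le j\le J$, with $\delta_J\approx1/10$. Take a smooth even dyadic partition $\sum\chi_j=1$, with $\chi_j$ supported in $\delta_j/2\le|e|\le2\delta_j$. The lower restriction is omitted for $j=0$ and the upper one for $j=J$. Put
\[
p_j=\chi_j(h)(1-P)\psi,\qquad q_j^*=\chi_j(h)P\psi,\qquad p=\sum p_j,\qquad q=\sum q_j .
\]
Then $\psi=p+q^*$, and $p,q$ annihilate the Fermi sea. Normal ordering always refers to $p,q$. By \eqref{shell}, $p_j(x)$ and $q_j(x)$ have operator norm $O(\sqrt{\delta_j})$, with the exception of $p_J$.

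Given a state, set $t_0=g^2$ and $t_j(x)=\delta_j(\|p_j(x)\Psi\|^2+\|q_j(x)\Psi\|^2)$ for $j\ge1$. Define
\[
t=\sum t_j,\qquad\beta=\sum\sqrt{t_j},\qquad e=\Big(\sum_j\|p_j\Psi\|+\|q_j\Psi\|\Big)^2,
\]
\[
\Theta=\sum_j\Big(\int wt_j\Big)^{1/2},\qquad M=|w|^{1/2}\Theta+\int wt .
\]
Summing $\min(\delta_j,t/\delta_j)^{1/2}$ gives $e\lesssim\sqrt t+t$. Thus $\int we\lesssim M$ and $\int w\beta^2\le\Theta^2\lesssim\Lambda\int wt$. Estimating the factor with the lower index by its operator norm, we find, with $\dg=\gamma-P$,
\begin{equation}\label{pair}
\|q_xp_y\Psi\|+\|q_xq_y\Psi\|\lesssim\beta_x+\beta_y,\qquad|\dg(x,y)|\lesssim e_x+e_y+\beta_x+\beta_y .
\end{equation}
If $T$ is bilinear in the fields with coefficient matrix $A$, then $\|[T^*,T]\|\lesssim\|A\|_\HS^2$. Hence
\begin{equation}\label{flip}
\|T^*\Psi\|\le\|T\Psi\|+C\|A\|_\HS .
\end{equation}
If $T=\int f_x\,\mathsf a_x\mathsf a'_x\,dx$ and $\mathsf a'$ is obtained from a Fermi field or its adjoint by a bounded operator, then $\|A\|_\HS^2\lesssim\int|f_x|^2\|\mathsf a_x\|^2$.

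We write $\tau_\kappa(x)=\re(\kappa\,\dg)(x,x)$ when $\kappa$ is a function of $h$.

\begin{lemma}[One-body bounds]\label{one}
Every state satisfies $\|\sqrt w\,\dg\sqrt w\|_1\lesssim M$. If $\E\varrho\lesssim1$, then also $\int wt\lesssim\int w\tau_h+CX|w|$.
\end{lemma}

\begin{proof}
Let $f=\sqrt w$, and let $\chi_j^\pm$ be the parts of $\chi_j(h)$ of positive and negative energy. The two diagonal blocks of $\dg$ have a sign and contribute at most $\int we$ to the trace norm. For $j\ge k$, the block $f\chi_j^\pm\dg\chi_k^\mp f$ contributes $O\big((\delta_j^{-1}\int wt_j)^{1/2}(\delta_k|w|)^{1/2}\big)$. This proves the first bound.

The IMS formula gives
\begin{equation}\label{ims}
\int f^2\tau_h=\tr h_+f\gamma f+\tr h_-f(1-\gamma)f-\int|\nabla f|^2\rho_\gamma .
\end{equation}
We have $h_\pm\gtrsim\sum_{j\ge1}\delta_j(\chi_j^\pm)^2$. By Plancherel's theorem for the kernels, $\delta_j\|[f,\chi_j^\pm]\|_\HS^2\lesssim|w|/\ell^2$. Commuting $f$ through the $O(\Lambda)$ factors $\chi_j^\pm$ gives the second bound.
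\end{proof}

Let $\cC(x,y)=\E\no{\psi^*_x\psi_x\psi^*_y\psi_y}$. By Wick's theorem,
\begin{equation}\label{wick}
\E n_xn_y=\cC-2\re\overline P\dg-|P|^2+\delta(x-y)\rho_\gamma .
\end{equation}
We will bound the terms linear in $\dg$ by Lemma \ref{one} and the following facts about the pointwise product $\circ$ of kernels. Let $0\le\gamma\le1$. If $k$ is positive definite, then $\|k\circ\gamma\|\le\sup k(x,x)$. Also $\|u\circ\gamma\|\lesssim1+\|\rho_\gamma\|_\infty$, because $0\le\hat u\lesssim1+|q|^{-2}\mathbf 1_{|q|<1}$. As $u$ has range $2R$, the latter bound survives conjugation by powers of $w$.

Let $R_0=(Kg\Lambda)^{-1/2}$, where $K$ is a large constant. Until $K$ is fixed, implicit constants do not depend on it. Put $u'=\varphi*\varphi*u_{R_0}\ge0$, and choose $c_0>0$ such that $u+u'\ge v/2$ on $|x|\le c_0R_0$. Define
\[
U=\iint_{|x-y|\le c_0R_0}\frac{w_x\|p_xp_y\Psi\|^2}{|x-y|},\qquad S_\rho^2=\rho^4\Theta^2+\rho^2U+\rho M .
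\]
A kernel $k$ has \emph{type $\rho$} if it vanishes for $|x-y|\ge C\rho$ and $|\partial^\mu k|\lesssim|x-y|^{-1-|\mu|}$ for $|\mu|\le2$.

\begin{lemma}[Two-body bounds]\label{two}
Let $k$ have type $\rho\in\{R,R_0\}$.
\begin{enumerate}
\item[(a)] The quantity $\int w_x\|\int k(x,y)T_y\,dy\,\Psi\|^2dx$ is $O(S_\rho^2)$ for $T=p^*p$ or $q^*q$. It is $O(S_\rho^2+\Lambda|w|)$ for $T=n$.
\item[(b)] If $k$ is supported in $A\times A$, then
\[
\Big|\iint w_xk(x,y)\big(\cC(x,y)-\|p_xp_y\Psi\|^2\big)\Big|\lesssim\Theta S_\rho+\Theta\Big(\int_Aw\Big)^{1/2}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) For $T=p^*p$, normal ordering gives the bound
\[
C\rho\iint_{|y-y'|\le C\rho}w\|p_yp_{y'}\Psi\|^2+C\rho M.
\]
Here $\|p_yp_{y'}\Psi\|^2$ is the pair density of the state restricted to the range of $1-P$. By counting in small cubes, the number of pairs within distance $C\rho$ is at most a constant times the number of pairs within distance $c_0\rho$ plus the number of points. This gives $O(\rho^2U+\rho M)$. For $q^*q$ use \eqref{pair} instead.

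Next, $n=p^*p-q^*q+B+B^*$ with $B=qp$. Use \eqref{pair} for $B$ and \eqref{flip} for $B^*$. For $f=k(x,\cdot)$ we have $\|f(\cdot+z)-f\|_2^2\lesssim\min(|z|,\rho)$. So \eqref{images} and \eqref{shell} give $\|[P,f]\|_\HS^2\lesssim\Lambda$.

(b) Expand $\cC$ in $p$ and $q$. Apart from $\|p_xp_y\Psi\|^2$, the terms with two annihilators are $O(\beta_x^2+\beta_y^2)$. The terms $(p^*p-q^*q)B$ and their adjoints contribute $O(\Theta S_\rho)$ by (a). It remains to treat $\E B_xB_y$.

Write $B=\sum_jB_j$ with $B_j=\sum_{\max(l,l')=j}q_lp_{l'}$, so that $\|B_j(x)\Psi\|\lesssim\sqrt{t_j(x)}$. Split $k$ into dyadic pieces at distances $\rho'\in[1,C\rho]$, the first piece containing the singularity. Let $f$ be one piece with one variable frozen. The coefficient matrix of $\int fB_j$ has Hilbert--Schmidt norm $O(\sigma_j)$, where
\[
\sigma_j^2=\min\{\delta_j\rho',(\delta_j\rho')^{-1}\}.
\]
The first bound follows from $\|f\|_2^2\lesssim\rho'$ and \eqref{shell}. For the second, the energies involved differ by $\gtrsim\delta_j$, so we may replace $f$ with $\delta_j^{-1}[h,f]$ and use \eqref{shell} again.

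Put $\theta_j^2=\int wt_j$. By \eqref{flip}, applied to either factor, the pair $(j,l)$ contributes at most a constant times
\[
\rho'^2\theta_j\theta_l+\Big(\int_Aw\Big)^{1/2}\min(\sigma_j\theta_l,\sigma_l\theta_j).
\]
The minima sum to at most $(\sum_j\sqrt{\sigma_j\theta_j})^2\lesssim\sum_j\sqrt{\sigma_j}\,\theta_j$. Summing over $\rho'$ completes the proof.
\end{proof}

\subsection{Screening}

Let $\phi_0=\varphi_{R_0}*\varphi_{R_0}*\phi$, and set
\[
\cX=\int wt+gU+K^2X|w|,\qquad\cF=g^{-1}\|\nabla\phi_0\|_w^2,\qquad\cY=\cX+\cF+\|\nu\|_w^2 .
\]
Since $gR_0^2\Lambda=1/K$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{absorb}
gM+g\Theta S_{R_0}\lesssim K^{-1/2}\cX,\qquad g^2(S_{R_0}^2+\Lambda|w|)\lesssim\cX/K .
\end{equation}
From $\phi-\phi_0=gu_{R_0}*(\varphi*n-\nu)$ and Lemma \ref{two}(a), we obtain
\begin{equation}\label{phi0}
\|\phi-\phi_0\|_w^2+R^2\|\nabla\phi\|_w^2\lesssim\cY .
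\end{equation}
Suppose that $|\partial^\mu F|\lesssim w^\theta\ell_1^{-|\mu|}$ for $|\mu|\ge1$, with $\ell_1\ge R$. Then
\begin{equation}\label{cut}
\varphi*(Fn)=\dv(F\bE)+F\nu+\cR_F,\qquad\|w^{-\theta}\cR_F\|_w^2\lesssim(g\ell_1R)^{-2}\cY .
\end{equation}
Indeed, $\cR_F=-\nabla F\cdot\bE+\int(F_y-F_x)\varphi(x-y)n_y\,dy$, and \eqref{phi0} and Lemma \ref{two}(a) apply.

Define $\vac(k)=\int k(x,x)b-\iint k|P|^2$. For $k=f\otimes\overline f$ it equals $\frac12\|[P,f]\|_\HS^2$. Hence $\vac$ is monotone for the order of quadratic forms. Let $G$ be the operator $f\mapsto\varphi*G_a(\varphi*f)$.

\begin{lemma}[Coercivity]\label{coer}
Let $W(x)\asymp w_x$ and, for $|x-y|\le2R$, $k(x,y)\asymp w_x$. Assume that both satisfy the derivative bounds of $w$. Then
\[
\frac g2\iint k\,u\,\cC+2\pi g\,\E\int W|\bE|^2-\frac g2\vac(\sqrt WG\sqrt W)\ge C^{-1}(gU+\cF)-CK^{-1/2}\cY .
\]
\end{lemma}

\begin{proof}
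With $f=\dv(\sqrt W\bE)$, Plancherel's theorem gives
\[
2\pi g\int W|\bE|^2\ge\frac g2\langle f,u_{R_0}*f\rangle+2\pi g\|\varphi_{R_0}*\varphi_{R_0}*(\sqrt W\bE)\|_2^2 .
\]
By \eqref{phi0}, the last term has expectation at least $C^{-1}\cF-o(1)\cY$. In the first term, replace $f$ with $\varphi*(\sqrt Wn)$. By \eqref{cut}, Lemma \ref{two}(a) and \eqref{absorb}, the cross term is $O(K^{-1/2}\cY)$. By \eqref{wick}, what remains is
\[
\frac g2\iint\sqrt{W_xW_y}\,u'\cC+\frac g2\vac(\sqrt Wu'\sqrt W)+O(gM).
\]
As a form, $G$ is at most $u'$ plus the multiplier $4\pi\hat\varphi_{R_0}^2/|q|^2$. On the torus there is also a zero mode, whose coefficient vanishes as $L\to\infty$. By \eqref{shell}, $\|[P,\sqrt We^{iqx}]\|_\HS^2\lesssim(|q|+g)|w|$. So replacing $u'$ with $G$ in $\vac$ costs $O(g|w|/R_0^2)=O(\cX/K)$. Now apply Lemma \ref{two}(b) and \eqref{absorb} to the two terms containing $\cC$.
\end{proof}

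The next lemma provides a state that responds to a given potential.

\begin{lemma}[Deformed Fermi sea]\label{anc}
Let $g^{-1/2}\le r_1\le g^{1/8}\ell$. Let $V$ be constant on the cubes of a grid of side $r_1$, supported in $D$ at distance at least $r_1$ from the wall, with $|V|\le g^{0.001}$. For $0\le\vartheta\le1$ there is $0\le\tilde\gamma\le1$ with bounded density such that
\[
\int w\tilde n^2+\int w\tilde\tau_h\le C\vartheta^2\!\int wV^2+Cg^2|w|,\quad\int w\tilde n^2\lesssim\vartheta^2\!\int wV^2,\quad\int wV\tilde n\le-\frac\vartheta C\int wV^2 .
\]
\end{lemma}

\begin{proof}
We use Bogovskii's theorem \cite[Section III.3]{G}. On a convex domain with bounded ratio of diameter to inradius, the equation $\dv\xi=f$ with $\int f=0$ has a solution $\xi\in W_0^{1,m}$, linear in $f$, with $\|\nabla\xi\|_m\lesssim\|f\|_m$ for all $1<m<\infty$.

Take a partition $\sum_z\zeta_z^2=1$ subordinate to balls $B(z,\ell)$ with $z\in D$. Solve the equation in $D\cap B(z,C\ell)$, with $f=-\vartheta V$ on $B(z,2\ell)$ and a compensating constant on a disjoint ball of radius $\ell$. Cut $\xi$ off within $r_1/2$ of the wall and mollify it at scale $1$. By Hardy's inequality, $\nabla\xi$, $\nabla^2\xi$, $\xi/\ell$ and, for $\Omega_\lambda$, $\xi/d$ have $L^m$ norms $O(\|f\|_m)$. Taking $m$ large shows that they are also $o(1)$ in $L^\infty$.

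Thus $\Xi(x)=x+\xi(x)$ is a diffeomorphism of $D$. With $\mathcal J$ its Jacobian, define the projection
\[
\gamma_z(x,y)=\sqrt{\mathcal J_x\mathcal J_y}\,P(\Xi x,\Xi y).
\]
By \eqref{images}, its density is $b+\bar\rho\dv\xi$ up to an error $o(1)\|f\|_2$ in $L^2$. Change variables in $\tr h\gamma_z$ and expand in $\Xi^{-1}-\mathrm{id}$. The linear term vanishes because $P$ is a minimizer. Hence $\tr h(\gamma_z-P)\lesssim\|f\|_2^2$.

Let $F=w\zeta_z^2$. Applying \eqref{ims} with the weight $2\sup F-F$ shows that $\gamma_z$ satisfies $\int F\tau_h\lesssim(\|f\|_2^2+\ell)\sup F$. Now put $\tilde\gamma=\sum\zeta_z\gamma_z\zeta_z$. The IMS error is $O(|w|/\ell^2)$. Mollification changes $V$ by a relative amount $o(1)$ in $L^2(w)$, so all three bounds follow by summing over $z$.
\end{proof}

\begin{proposition}[Local energy and screening]\label{screen}
Let $g^{3/2}(g\ell)^{-4}\le\alpha\le2\Lambda^{-3/2}$ and $a=a_D+\alpha w\mathbf 1_{D^R}$. For a ground state of $H_a$,
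\[
\int_{D^R}w\,\E\phi^2\lesssim g^2\sqrt{\Lambda/\alpha}\,|w| .
\]
Moreover, there is a state with the same distribution of positions, with energy at most $E_a+C\alpha X|w|$, and with $\cY\lesssim X|w|$.
\end{proposition}

\begin{proof}
The idea is to measure the potential and mix in a sea that responds to it. Norms of $\phi$ itself are taken over $D^R$.

Let $r_1\approx(\alpha X)^{-1/4}$. For each grid cube $Q\subset D$ at distance at least $r_1$ from the wall, let $y_Q$ be the mean of $\phi$ over $Q$. Let $\sigma_Q^2=g^2/\sqrt w$, evaluated at its centre. Multiply the ground state by
\[
\prod_Q(2\pi\sigma_Q^2)^{-1/4}e^{-(z_Q-y_Q)^2/4\sigma_Q^2}
\]
and form the mixture over all outcomes $(z_Q)$. This preserves the distribution of positions. Since $\int|\nabla G_a\mathbf 1_Q|^2\lesssim|Q|^2/r_1$ and $\E\varrho\lesssim1$, we have $\E|\nabla_Xy_Q|^2\lesssim g^2/r_1$. So the energy rises by $O(|w|r_1^{-4})=O(\alpha X|w|)$. All quantities below refer to this mixture.

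Let $V$ be $z_Q$ truncated at $\pm g^{0.001}$ on each $Q$, and zero elsewhere. Proposition \ref{unif} controls the truncation error. Poincar\'e's inequality for $\phi_0$ and \eqref{phi0} give, for any fixed $\eta>0$,
\begin{equation}\label{V}
\|V-\phi\|_w^2\le\eta\|\phi\|_w^2+C_\eta\,gr_1^2\,\cY .
\end{equation}
In the uncovered layer at the wall, we compared $\phi_0$ with its mean over an inward segment of length $Cr_1/\eta$.

For each outcome, mix the state with $\tilde\gamma$ from Lemma \ref{anc}, using $\bar c^2=\alpha w$. By Lemma \ref{one}, the corresponding quantity $\tilde M$ satisfies $g\E\tilde M\lesssim\vartheta^2\|V\|_w^2+X|w|$. We compute the mean change of energy up to errors
\[
O\big(\alpha\,(K^{-1/2}\cY+\vartheta^2\|V\|_w^2)\big).
\]

The kinetic energy changes by at most $-\alpha\int w\tau_h$. By \eqref{mix} and \eqref{wick}, the short-range energy changes by at most $-\frac g2\iint(1-c_x^2c_y^2)u\,\cC$. Indeed, the terms containing $\tilde n$ are controlled by Lemma \ref{two}(a). The exchange terms containing $\dg$ or $\tilde\gamma-P$ are $O(\alpha g(M+\tilde M))$, as is the change of $gv_R(0)N$. The coefficient of $|P|^2$ is $1-(c_xc_y+\bar c_x\bar c_y)^2\lesssim\alpha w_x|x-y|^2/\ell^2$.

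For the long-range energy, put $\alpha W=1-c^4$. In the last three terms of \eqref{mix}, replace $\gamma$ and $\tilde\gamma$ with $P$. These terms then contribute $\frac g2\vac(k\circ G)$, where $k=2(c\bar c)_x(c\bar c)_y+\bar c_x^2\bar c_y^2$. We may replace $k$ with $\alpha\sqrt{W_xW_y}$, since the difference is $O(\alpha(w_x+w_y)\min(1,|x-y|^2/\ell^2))$. For the first term of \eqref{mix}, we have
\[
\varphi*n^c=\dv(c^2\bE)+c^2\nu+\alpha\mu,\qquad\mu=\varphi*(w\tilde n)-\cR_w .
\]
So by \eqref{thomson},
\[
\cD_a(\varphi*n^c)-\cD_a(\varphi*n)\le\alpha\Big(-2\pi g\int W|\bE|^2+\int c^2\phi\mu+\frac12\int\frac{\mu^2}w\Big).
\]

The new energy is at least $E_a$. Put $\eta_0=(g\ell R)^{-2}$. Lemmas \ref{one}, \ref{coer} and \ref{anc}, together with \eqref{phi0} and \eqref{cut}, give, once $K$ is fixed large enough,
\[
\cY+\vartheta\|V\|_w^2\lesssim X|w|+(\eta_0+\alpha^2)\|\phi\|_w^2+\vartheta^2\|V\|_w^2+\vartheta\|V\|_w\big(\|V-\phi\|_w+\alpha\|\phi\|_w+\sqrt\cY\big).
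\]
Taking $\vartheta$ a small constant and using \eqref{V}, we get $\|\phi\|_w^2\lesssim gr_1^2\cY\asymp\cY/\sqrt{\alpha\Lambda}$. Taking $\vartheta=0$, we get $\cY\lesssim X|w|+(\eta_0+\alpha^2)\|\phi\|_w^2$. The assumption on $\alpha$ implies $(\eta_0+\alpha^2)/\sqrt\alpha=o(1)$, and both claims follow.
\end{proof}

From now on we fix
\[
\ell=g^{-1}\Lambda^{1/8},\qquad\alpha=\Lambda^{-3/2}.
\]
Then $g^2\Lambda^{-1/4}|w|\asymp\lambda^2/\ell$, and $g^{2+\epsilon}|w|$ is negligible. The relaxation of the Hamiltonian is affordable:
\begin{equation}\label{relax}
E_{a_D+2\alpha w\mathbf 1_{D^R}+a'}\ge E(D)-C\lambda^2/\ell-C\int a'\qquad(0\le a'\le g).
\end{equation}
To see this, integrate \eqref{HF}. Remove $a'$ by Proposition \ref{unif}. Lower the coefficient of $w$ to $g^{3/2}$ by Proposition \ref{screen}, at a cost $O(g^2\sqrt{\alpha\Lambda}|w|)$. Then bound $w$ by a multiple of the weight with $\ell=g^{-5/4}$, and lower its coefficient to $g^{5/2}$ in the same way. Remove the rest by Proposition \ref{unif}. The last two costs are negligible.

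We use two \emph{reference states}. On $\Omega_\lambda$, let $\Psi_\Omega$ be the state of Proposition \ref{screen} with coefficient $g$ in place of $\alpha$. Its relaxed energy is at most $E(\Omega_\lambda)$ plus a negligible term. On the torus, let $\Psi_\T$ be a ground state of $H_{a_\T}$ with definite momentum. Its energy is at most that of the Fermi sea. So \eqref{wick} and Lemmas \ref{one} and \ref{coer} with weight $1$ give $\cY\lesssim X|\T|$, and translation invariance transfers this to the weight $w$. Both states therefore satisfy $\E\varrho\lesssim1$ and
\begin{equation}\label{ref}
\cY+g^{-1}\|\nu\|_w^2\lesssim X|w|,\qquad|w|^{1/2}\Theta+M\lesssim g\Lambda|w|,\qquad S_R\lesssim g^{0.004}|w|^{1/2}.
\end{equation}

\subsection{The charge near the Fermi surface}

Divide $\{j:g^{0.89}\le\delta_j\le g^{0.8}\}$ into three intervals $I_1<I_2<I_3$ of comparable length. Fix one of them, $I$. Let $s_j$ be $1$ to the left of its middle third, $0$ to the right, and affine in between. Then $|s_j-s_{j+1}|\lesssim1/\Lambda$. Put
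\[
s=\sum s_j\chi_j(h),\quad\psi_s=s\psi,\quad n^{(1)}=\no{\psi^*\psi_s+\psi_s^*\psi},\quad n^{(2)}=\no{\psi_s^*\psi_s},
\]
and $T_j=\int w^2t_j$, $T(I)=\sum_{j\in I}T_j$.

\begin{lemma}[Approximate neutrality]\label{neutral}
For a reference state and $m=1,2$, up to a negligible term,
\[
\int_Dw^2\|\varphi*n^{(m)}(x)\Psi\|^2dx\lesssim\Lambda^{-2}\,T(I).
\]
\end{lemma}

\begin{proof}
All fields are extended periodically, as in Section \ref{s2}. Convolving with a positive band-limited function, we may replace $w$ with a comparable weight whose frequencies satisfy $|q|\le g$. Norms and inner products below carry the weight $w^2$. Let $n_{jk}=\no{(p_j^*+q_j)(p_k+q_k^*)}$.

\emph{Step 1: single terms.} Let $\int|f|\langle gx\rangle^{16}\lesssim1$, $j\le k$ and $j<J$. We claim that
\begin{equation}\label{xray}
\|f*n_{jk}\Psi\|^2+\|f*n_{kj}\Psi\|^2\lesssim\vartheta\,2^{j-k}T_k+\delta_j\|f\|_2^2|w| .
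\end{equation}
Here $\vartheta=1$ in general, and $\vartheta<1$ is allowed if $\hat f$ is supported in $\delta_k/\vartheta\le|q|\le\vartheta$.

By \eqref{flip}, it suffices to treat $\mathsf a_j\mathsf a_k\Psi$ with $\mathsf a_k\in\{p_k,q_k\}$. The case $\vartheta\asymp1$ follows from $\|\mathsf a_j\|\lesssim\sqrt{\delta_j}$. For small $\vartheta$, split $\mathsf a_k$ smoothly into angular patches of diameter $\vartheta$ and direction $\omega$. Only the part of $\mathsf a_j$ with frequencies within $O(\vartheta)$ of $-\omega$ contributes, and its norm is $O(\vartheta\sqrt{\delta_j})$.

If $q=k_1+k_2$ is the frequency of such a product, then $q\cdot(k_2-k_1)=O(\delta_k)$. Therefore $|q\cdot\omega|\lesssim\vartheta|q|$. Each $q$ satisfies this for $O(1/\vartheta)$ patches, also after multiplication by the weight. Plancherel's theorem gives the factor $\vartheta^{-1}\vartheta^2$ and proves \eqref{xray}.

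\emph{Step 2: high frequencies.} Let $\Pi_Q$ be a smooth radial multiplier equal to $1$ for $|q|\le Q$ and to $0$ for $|q|\ge2Q$. Let $\Pi=\Pi_{g^{0.51}}$. In $n^{(m)}$ the lower index has $\delta_j\le g^{0.8}$, so $\delta_j\|\varphi\|_2^2\lesssim g^{2.2}$. Apply \eqref{xray} with $\vartheta=1$ if $\delta_k\ge g^{0.7}$, and with $\vartheta=g^{0.19}$ otherwise. In the second case, the part of $\varphi$ with $|q|\ge\vartheta/2$ is $O(g^\infty)$. It follows that $\|(1-\Pi)\varphi*n^{(m)}\Psi\|^2$ is negligible.

\emph{Step 3: almost orthogonality.} For $\mathbf j=(j,k)$, let $\mathbf n_{\mathbf j}=\Pi n_{jk}\Psi$. Consider two pairs with $l=\max\mathbf j\le l'=\max\mathbf j'$, and let $\Delta$ be the diameter of the set of their four indices. If $\delta_{l'}\le g^{1/2}$, we claim that for some fixed $\epsilon>0$, up to a negligible term,
\begin{equation}\label{orth}
|\langle\mathbf n_{\mathbf j},\mathbf n_{\mathbf j'}\rangle|\lesssim2^{-\epsilon\Delta}\sum_{i\in\mathbf j\cup\mathbf j'}T_i .
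\end{equation}
Estimate \eqref{xray} gives decay in the gap within each pair, and its last term is $O(g^{2.03}|w|)$. It remains to obtain decay when $l'-l$ is large.

Let $Q=\sqrt{\delta_l\delta_{l'}}$. For $(1-\Pi_Q)\mathbf n_{\mathbf j}$, use \eqref{xray} with $\vartheta=2^{(l-l')/2}$. The other part of the inner product is $\int\langle F_x\Psi,n_{\mathbf j'}(x)\Psi\rangle dx$ with $F=\Pi(w^2\Pi_Q\Pi n_{\mathbf j})$. We have $\|F_x\|\lesssim w_x^2\delta_l$, and the frequencies of $F$ are much smaller than $\delta_{l'}$. So only the terms $p_{j'}^*p_{k'}$ and $q_{k'}^*q_{j'}$ with $|j'-k'|\le2$ contribute. Their factors commute with $F_x$, since the energies are disjoint. This part is thus $O(2^{l-l'}\sqrt{T_{j'}T_{k'}})$, which proves \eqref{orth}.

\emph{Step 4: localization in scale.} Let $\sigma_{\mathbf j}=(s_j+s_k)/4$ or $s_js_k/2$, according to $m$. Expanding $\|\sum\sigma_{\mathbf j}\mathbf n_{\mathbf j}\|^2+\|\sum\bar\sigma_{\mathbf j}\mathbf n_{\mathbf j}\|^2$ gives
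\[
\Big\|\sum\sigma_{\mathbf j}\mathbf n_{\mathbf j}\Big\|^2\le\|\Pi n\Psi\|^2+C\sum_{\mathbf j,\mathbf j'}|\sigma_{\mathbf j}-\sigma_{\mathbf j'}|^2|\langle\mathbf n_{\mathbf j},\mathbf n_{\mathbf j'}\rangle| .
\]
On the support of $\Pi$ we can divide by $\hat\varphi\hat\varphi_{R_0}^2$. The equation for $\phi$ then gives $\|\Pi n\Psi\|^2\lesssim g^{0.02}\cF+\|\nu\|_w^2$, which is negligible. For the even extension of $n$, one applies this to each of the boundedly many neighbouring images.

If $\delta_{l'}>g^{1/2}$, a term of the sum vanishes unless $|j'-k'|\le2$ and $\sigma_{\mathbf j}\ne0$. The latter forces $\delta_l\lesssim g^{0.51}$. The commutation argument of Step 3 then gives a factor $g^{0.01}$.

For the other terms we use \eqref{orth} and $|\sigma_{\mathbf j}-\sigma_{\mathbf j'}|\lesssim\Delta/\Lambda$. Those with all indices in $I$ sum to $O(\Lambda^{-2}T(I))$. The remaining nonzero terms have $\Delta\gtrsim\Lambda$ and are negligible.
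\end{proof}

\section{Asymptotics of the ground state energy}\label{s5}

We now compare the two geometries. Let
\[
E^0(D)=\tr hP-\frac g2\iint u|P|^2-\frac g2v_R(0)\tr P .
\]
By \eqref{wick}, every state satisfies $\E H_a=E^0(D)+\int\mathfrak q$, where
\[
\mathfrak q(x)=\tau_h+\frac g2\int u\,(\cC-2\re\overline P\dg)\,dy-\frac g2v_R(0)\E n+\E\Big(2\pi g|\bE|^2+\frac12a\phi^2\Big).
\]
For $\Psi_\T$ this is a constant $\mathfrak q_L$. For $\Psi_\Omega$ it is nonnegative outside $\Omega_\lambda$.

\subsection{Gluing}

We consider two situations. In the first, $D=\Omega_\lambda$ consists of a single region, with source $\Psi_\T$. In the second, $D=\T$ consists of the region $\Omega_\lambda$ with source $\Psi_\Omega$, and the region $\T\setminus\Omega_\lambda$ with source $\Psi_\T$. At a point $x$, the quantities $\psi,\psi_s,\mathfrak q,\beta,\dots$ refer to the source of its region, whose Fermi projection we call $P_*$. The symbols $P,b$ refer to $D$, and $T(I)$ is summed over the sources.

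\begin{proposition}[Gluing]\label{glue}
In both situations, $E(D)\le E^0(D)+\int_D\mathfrak q+C\lambda^2/\ell$.
\end{proposition}

\begin{proof}
Negligible terms are omitted throughout.

\emph{Step 1: the trial state.} Let $\ell'=g^{-0.97}$. Choose $c$ such that $c,\bar c$ are smooth at scale $\ell'$, $c=0$ for $d\le\ell'$, and $c=1$ for $d\ge4\ell'$. Let $\tilde\psi_1,\tilde\psi_2,\tilde\psi_3$ be independent fields in the state $P$. With $s$ now a function of the operator $h$ on $D$, set
\[
\psi'=(1-wsw)(c\psi+\bar c\tilde\psi_1)+ws\bar w\,\tilde\psi_2+w\sqrt{2s-s^2}\,\tilde\psi_3 .
\]
This is a Fermi field, because $(1-wsw)^2+ws\bar w^2sw+w(2s-s^2)w=1$. The free kernel of $s$ is $O(\langle z\rangle^{-2}\langle g^{0.9}z\rangle^{-\infty})$. Freezing the coefficients at $x$ therefore gives
\begin{equation}\label{split}
\psi'=c(\psi-w^2\psi_s)+\bar c\tilde\psi_1+\mathsf r+\tilde{\mathsf r},\qquad\|\mathsf r_x\|^2\lesssim g^{1.04}w_x^2,\qquad\|\tilde{\mathsf r}_x\|^2\lesssim g^{0.8}w_x^2 .
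\end{equation}
Here $\mathsf r$ involves only the sources and $\tilde{\mathsf r}$ only the fields $\tilde\psi_i$. Note that $g^{1.04}=\ell'^{-2}g^{-0.9}$.

We normal order with respect to the product of all the Fermi seas. Then $\gamma'=\gamma_0+\dg'$, where $\gamma_0$ is the result of the construction when the sources are Fermi seas, and $\dg'(x,y)=\E\no{\psi'^*_y\psi'_x}$. We claim that for $|x-y|\le2R$,
\begin{equation}\label{g0}
|(\gamma_0-P)(x,y)|\lesssim g^{1.04}w_x+\omega_x,\qquad\omega=\mathbf 1_{\Omega_\lambda}(\mathbf 1_{d>\ell}\,d^{-2}+\lambda^{-3/2}),\qquad\int\omega\lesssim\frac{\lambda^2}\ell .
\end{equation}

To see this, freeze the coefficients in all terms of $\psi'$. By \eqref{images}, we may replace $P_*$ with $P$ on the support of $c$. If the coefficients at $x$ and $y$ were equal, the frozen field would have two-point function $P$. By symmetry in $x$ and $y$, the error is quadratic in their differences, hence $O(w\ell'^{-2})$. Two freezing remainders together give $O(g^{1.04}w)$.

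Each cross term has the form
\[
w_xF_1(y)\int s(x,z)(F_2(z)-F_2(x))\kappa(z,y)\,dz,
\]
where $F_1,F_2$ are coefficients and $\kappa$ is a Fermi projection, possibly multiplied by $s$. For $d(x)<\ell'/2$ this is $O(g^\infty)$. Otherwise we may use the free kernels, with an error $O(g^{1.1}w)$. Expand $F_2$ at $x$. The quadratic remainder gives $O(g^{1.04}w)$. The linear term contains the Fourier transform of $\kappa\nabla_ks$, which is odd and $O(1/|x-y|)$. Adding the term with $x$ and $y$ exchanged leaves $O(w\ell'^{-2})$. This proves \eqref{g0}.

\emph{Step 2: the long-range energy.} We have $n'=\no{\psi'^*\psi'}+\sigma$ with $\sigma=\rho_{\gamma_0}-b$. The first summand in \eqref{split} contributes $c^2(n-w^2n^{(1)}+w^4n^{(2)})$. Apply \eqref{cut} in each region to obtain an identity between vectors,
\[
\varphi*n'\,\Psi=\dv(c^2\bE\Psi)+c^2\nu\Psi+\nu_1+\nu_2 .
\]
Here $\|\nu_2\|\lesssim\varphi*\omega$ comes from the last term in \eqref{g0}, and $\nu_1$ collects everything else. We claim that
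\begin{equation}\label{nu1}
\int w^{-1}\|\nu_1\|^2\lesssim\Lambda^{-2}T(I).
\end{equation}
The terms $n^{(m)}$ are covered by Lemma \ref{neutral}. Moving their coefficients through $\varphi$ gains a factor $R/\ell'$, and the case $\vartheta=1$ of \eqref{xray} uses only the size of the kernel. The term $\cR_{c^2}$ and the rest of $\sigma$ are negligible by \eqref{cut} and \eqref{g0}. By \eqref{flip}, the remaining smeared terms have the following squared norms.
\begin{itemize}
\item Terms containing $\tilde{\mathsf r}$, or pairing $\tilde\psi_1$ with $\psi_s$ or $\mathsf r$, give $O(w^2g^{0.8}R^{-3})$. Indeed, each such monomial or its adjoint annihilates $\Psi$.
\item The other terms containing $\mathsf r$ give $O(w^2g^{1.04}(\varphi*e+g))$.
\item The terms $\bar c^2\tilde\psi_1^*\tilde\psi_1$, $c\bar c\,\psi^*\tilde\psi_1$ and its adjoint give $O(R^{-4}+R^{-3}\varphi*e)$ and are supported in $d\le5\ell'$. Here we use that $\|[P,f]\|_\HS^2\lesssim R^{-4}$ for $f$ of the size and smoothness of $\varphi$, and that $P_*-P=O(\ell'^{-2})$ on the support of $c$.
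\end{itemize}
Since $R^{-4}\ell'=g^{1.01}$, all these contributions are negligible, and \eqref{nu1} follows.

Take $a=a_D+2\alpha w\mathbf 1_{D^R}+\varphi*\omega+L^{-1}\mathbf 1_{\Omega_\lambda}$. On $D$, it is at least the function $a$ of the source plus $\alpha w+\varphi*\omega$. Since $|\sum\nu_i|^2/\sum a_i\le\sum|\nu_i|^2/a_i$, \eqref{thomson} gives
\begin{equation}\label{long}
\E'\cD_a(\varphi*n')\le\int_D\E\Big(2\pi g|\bE|^2+\frac12\nu\phi\Big)+C\Lambda^{-1/2}T(I)+C\lambda^2/\ell .
\end{equation}

\emph{Step 3: the short-range energy.} Off the diagonal,
\[
\E'n_xn_y=\cC'-2\re\overline{\gamma_0}\dg'-|\gamma_0|^2+\sigma_x\rho_{\dg'}(y)+\rho_{\dg'}(x)\sigma_y+\sigma_x\sigma_y .
\]
Note that $g\int u\lesssim g^{0.01}$ and $\int u|P|\,dy\lesssim\Lambda$. By \eqref{g0}, \eqref{pair} and \eqref{ref}, we may drop the terms containing $\sigma$. We may also replace $\gamma_0$ with $P$ in the third term and with $P_*$ in the second. Errors carrying $\omega$ are controlled by $\E\varrho\lesssim1$. Likewise, $gv_R(0)(\tr\gamma'-\tr P-\int_D\E n)$ is negligible, since $v_R(0)\lesssim1/R$.

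In $\dg'$, the terms containing $\mathsf r$ are $O(wg^{0.52}(e_x+e_y+g)^{1/2})$ and contribute negligibly. In the term $c_xc_y\dg$ we may drop the factors $c$, because
\[
\int_{d\le5\ell'}(e+\beta)\lesssim(\ell'\lambda^2)^{1/2}\Theta+X|w|\lesssim g^{1.01}|w| .
\]
In the terms containing $s$, replace $P_*$ with $P_0$ and evaluate the coefficients at one point. The radial multiplier $\Sigma$ with kernel $uP_0$ is bounded and has Lipschitz constant $O(R)$. On the support of $s$ it is therefore constant up to $O(g^{0.3})$. By Lemma \ref{one}, these terms reduce to bounded multiples of $g\int c^2w^{2m}\,\E\,\varphi*n^{(m)}$, $m=1,2$. By Lemma \ref{neutral}, they are $O(g\Lambda^{-1}\sqrt X|w|)=O(\lambda^2/\ell)$.

The function $\cC'$ is the normal-ordered quartic expectation of $c\psi+\mathsf x$, where $\mathsf x=\mathsf r-cw^2\psi_s$. A pair of annihilators, one of which comes from $\mathsf x$, is $O(w(\beta_x+\beta_y))$ on $\Psi$. This follows as in \eqref{pair}, using $\sqrt{ge}\lesssim\beta$. So the monomials in $\cC'-c_x^2c_y^2\cC$ with two annihilators contribute $O(g\Theta S_R)$.

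Up to adjoints, every other monomial is $T_yB_x$, where $B$ is a pair of annihilators. If there are four annihilators, we arrange that $T$ contains $\mathsf x$. If $T$ does not contain $\mathsf x$, Lemma \ref{two}(a) gives $O(g\Theta S_R)$. If it does, dyadic decomposition and \eqref{flip} give
\[
\|(u*T)_x^*\Psi\|\lesssim w\,\big(u*\beta+\Lambda^2(g^{0.8}R)^{1/2}\big).
\]
All these contributions are negligible by \eqref{ref}.

It remains to remove $c_x^2c_y^2$ in front of $\cC$. For $\Psi_\Omega$, apply Lemma \ref{two}(b) to $k=(1-c_x^2c_y^2)u\ge0$ with $A=\{d\le5\ell'\}$. The term $\|p_xp_y\Psi\|^2$ has the favourable sign. For $\Psi_\T$, translation invariance turns the difference into $g\ell'\lambda^2\int k(z)\cC(z,0)\,dz$, with $k$ of type $R$. By Lemma \ref{two}(b) with weight $1$, this is $O(g^2\Lambda\ell'\lambda^2)$, which is negligible.

Thus the short-range and self-energy terms are at most the corresponding terms of $E^0(D)+\int_D\mathfrak q$, plus $C\lambda^2/\ell$.

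\emph{Step 4: the kinetic energy of the excitations.} Let $\mathsf m(k)=g^{0.9}+||k|-1|$ and $\ell_1\in\{\ell',\ell\}$. Let $S(A)$ be the class of symbols with $|\partial_x^\mu\partial_k^{\mu'}\sigma|\lesssim A\,\ell_1^{-|\mu|}\mathsf m^{-|\mu'|}$. The metric $dx^2/\ell_1^2+dk^2/\mathsf m^2$ and the weights $w,\mathsf m$ are temperate, uniformly in $g$. By the Weyl calculus \cite[Theorems 18.5.4 and 18.6.3]{Ho}, each order in the expansion of a product gains $(\ell_1\mathsf m)^{-1}\le g^{0.07}$, and symbols in $S(1)$ give bounded operators. For periodic symbols, the bound holds on periodic functions as well. In symmetric products the first order vanishes.

Let $B=(1-wsw)h(1-wsw)$. In each region, $cBc$ equals the symmetric part of $c^2(h-2w^2hs+w^4hs^2)$, plus a remainder $\cR\in S(g^{1.04}w)$. Whether $s$ is taken on the source or on $D$ matters only to order $g^\infty w$. By Lemma \ref{one}, such remainders have negligible trace against $\dg$. Since $w=1$ on the support of $\bar c$, we obtain
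\begin{equation}\label{drop}
\int_D\tau_h-\tr h\,\dg'=\int_D\big(\bar c^2\tau_{h(1-s)^2}+w^2\tau_{hs}+w^2\tau_{hs(1-s)}+w^2\bar w^2\tau_{hs^2}\big).
\end{equation}
Let $I^-$ be the interval preceding $I$, or the empty set if $I=I_1$. We show that \eqref{drop} is at least $C^{-1}T(I^-)-C\lambda^2/\ell$.

For $\Psi_\T$ this is immediate. Each $\tau$ in \eqref{drop} is a nonnegative constant, and $\tau_{hs}\gtrsim\sum_{j\in I^-}t_j$.

For $\Psi_\Omega$, split off $\sum_{j\in I^-}h\chi_j^2$ from $hs$. For $\kappa=h\chi_j^2$ or $\kappa=h(1-s)^2$, the roots $\kappa_\pm^{1/2}$ are symbols. The calculus then gives, for the corresponding $F=w^2$ or $F=\bar c^2$,
\[
\int F\tau_\kappa=\tr\kappa_+^{1/2}F\kappa_+^{1/2}\gamma+\tr\kappa_-^{1/2}F\kappa_-^{1/2}(1-\gamma).
\]
This is nonnegative, and it is $\gtrsim T_j$ in the first case. The other terms are $\tr f\kappa f\dg$, with $f\in\{w,w\bar w\}$ and $0\le\kappa(e)/e\le1$. As in \eqref{ims}, each is at least
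\[
-\sum_{e_a\le0<e_{a'}}|\langle f_a,ff_{a'}\rangle|^2\big(\kappa(e_{a'})-\kappa(e_a)\big)\ge-\int|\nabla f|^2b\ge-C\lambda^2/\ell .
\]

\emph{Step 5: the kinetic energy of the sea.} We show that $\tr h\gamma_0\le\tr hP+C\lambda^2/\ell$. Let $c_i$ be the restrictions of $c$ to the regions, and let $A=swhws$. Then
\[
\tr h(\gamma_0-P)=\tr\cR_1P+\tr\cR_2P+\sum_i\tr c_iBc_i(P_*-P),
\]
where
\[
\cR_1=wAw+\bar wA\bar w-A+\{s,whw\}-\{h,wsw\},\qquad\cR_2=\sum_ic_iBc_i+\bar cB\bar c-B .
\]

The expansion of $\cR_1$ starts at second order. Each derivative of $s$ carries a factor $1/\Lambda$, so $\cR_1\in S\big(w\ell^{-2}(1+(\mathsf m\Lambda)^{-1})\big)$. By \eqref{shell}, the shell $\mathsf m\asymp\delta$ contributes $O(|w|\ell^{-2}(\delta+1/\Lambda))$ to the trace. The $O(\Lambda)$ dyadic shells sum to $O(\lambda^2/\ell)$.

Up to $O(g^\infty w)$, $\cR_2$ is a sum of products $F(x)\,\partial_k^\mu(h(1-s)^2)$, with $|\mu|\ge2$ and $F$ supported in $\ell'\le d\le4\ell'$. The second factor vanishes near the unit sphere, and its integral over the unit ball is zero. So the identity term in the sum over images vanishes, and the other terms are $O(g^\infty)$.

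The last sum comes only from the region $\Omega_\lambda$. Decompose $cBc$ as in Step 4. The free kernel of $hP$ is $O(\langle z\rangle^{-3})$, and $h(1-s^m)P$ is a smooth multiplier. By \eqref{images}, the main part is $O(\lambda^2/\ell'^2+\lambda^{3/2})$. By Plancherel's theorem on dyadic shells, the kernel of $\cR-|\nabla c|^2$ has $L^1$ norm $O(w\ell'^{-2}g^{-1.8})=O(g^{0.14}w)$ in one variable. Up to $O(g^\infty w)$, it is supported in $d\ge\ell'/2$. So $\cR$ contributes $O(g^{0.14}\lambda^2/\ell')$. Both terms are negligible.

\emph{Step 6: the choice of $I$.} Combining \eqref{relax} and \eqref{long} with Steps 3--5, we obtain
\[
E(D)\le E^0(D)+\int_D\mathfrak q+C\lambda^2/\ell+\big(C\Lambda^{-1/2}T(I)-C^{-1}T(I^-)\big).
\]
If the last bracket is nonpositive for $I=I_2$ or $I=I_3$, we are done. Otherwise $T(I_1)\lesssim\Lambda^{-1}T(I_3)\lesssim g^2|w|$, and we take $I=I_1$.
\end{proof}

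\subsection{Proof of Theorem \ref{main}}

In the first situation, Proposition \ref{glue} gives
\[
E(\Omega_\lambda)-E^0(\Omega_\lambda)\le\mathfrak q_L|\Omega_\lambda|+C\lambda^2/\ell.
\]
In the second, it gives
\[
\mathfrak q_L|\T|\le E(\Omega_\lambda)-E^0(\Omega_\lambda)+\mathfrak q_L|\T\setminus\Omega_\lambda|+C\lambda^2/\ell .
\]
These bounds hold for all large $\lambda$ and then all large $L$. Hence $\mathfrak q_L$ has a limit $\mathfrak q_\infty$, which is independent of $\Omega$, and
\begin{equation}\label{gc}
E(\Omega_\lambda)=E^0(\Omega_\lambda)+\mathfrak q_\infty|\Omega_\lambda|+O(g\Lambda^{-1/8}\lambda^2).
\end{equation}

It remains to restore the long-range part of the exchange energy in $E^0$. We have $\tr P=\bar\rho|\Omega_\lambda|+O(\lambda^2)$ and $v_R\lesssim\min(R^{-1},v)\lesssim R^{-1/2}\langle z\rangle^{-1/2}$. Insert \eqref{images} into $\iint v_R|P|^2$. The remainder contributes $O(\lambda^2/R+\lambda^{3/2}\log\lambda)$. The reflected terms, and the missing integral over $y\notin\Omega_\lambda$, contribute $O(R^{-1/2}\int\langle d\rangle^{-3/2})=O(R^{-1/2}\lambda^2)$. Up to a negligible term, therefore,
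\[
E^0(\Omega_\lambda)=\tr hP-\frac g2\iint v|P|^2+\frac g2\Big(\int v_R|P_0|^2-v_R(0)\bar\rho\Big)|\Omega_\lambda| .
\]
Now $\tr hP=\mathcal E_0(\lambda)-N_\lambda$. By Lemma \ref{can}, $E(\Omega_\lambda)=\mathcal E_g(\lambda)-N_\lambda+o(\lambda^2)$. Insert \eqref{free} into \eqref{gc} and call the total volume coefficient $e_{xc}(g)$. \qed

\subsection{Proof of Theorem \ref{jel}}

Interpolate linearly between the two backgrounds. Their difference $\dot b$ is $O(\langle d\rangle^{-2}+\lambda^{-3/2})$. Along the interpolation, the derivative of the grand-canonical energy is $-\int\dot b\;\E(\varphi*\phi+gu*n)$. By Proposition \ref{unif}, this is $O((g^{1/500}+gR^2)\lambda^2)$. Moreover,
\[
\tr hP=-\frac25\bar\rho|\Omega_\lambda|+\frac{|\partial\Omega_\lambda|}{16\pi}+o(\lambda^2)
\]
by \cite[Theorem 1.1]{FL}. The result follows from Theorem \ref{main} and Lemma \ref{can}. \qed

\appendix
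\section{Fixing the particle number}\label{app}

Here we show that exact neutrality does not affect the surface term. Constants in this appendix may depend on $g$.

\begin{lemma}[Neutral sector]\label{can}
Let $D=\Omega_\lambda$, let $b$ be as in Proposition \ref{unif}, and assume $N_0=\int b\in\mathbb N$. Then the lowest energy of $H_0$ with $N_0$ particles is $E(\Omega_\lambda)+O(\lambda^{5/3})$.
\end{lemma}

\begin{proof}
Only the upper bound needs proof. Take a ground state, with $N$ particles. Averaging $\E\phi$ over a sphere of radius $C\lambda$ around $\Omega_\lambda$ shows that $|N-N_0|\lesssim\lambda$. The expectations of $\sum h_i$ and of the Coulomb energy $\mathcal W$ are both at least $-C\lambda^3$, and their sum is $O(\lambda^3)$. So both are $O(\lambda^3)$.

If $N>N_0$, trace out $N-N_0$ particles and put $\theta=N_0/N$. The one-body energy is multiplied by $\theta$. The Coulomb energy becomes at most
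\[
\theta^2\,\E\mathcal W-\theta(1-\theta)g\langle b,v*\E n\rangle+\frac g2(1-\theta)^2\langle b,v*b\rangle .
\]
By Proposition \ref{unif}, $\langle b,v*\E n\rangle=O(\lambda^3)$. Since $1-\theta\lesssim\lambda^{-2}$, the cost is $O(\lambda)$.

If $N<N_0$, choose a ball $B$ of radius $\lambda^{1/3}$ with $3B\subset\Omega_\lambda$. Mix with the empty state, using $c=0$ on $2B$ and $c=1$ outside $3B$. In the resulting sector with $N_0-k$ particles, add the $k$ lowest Dirichlet orbitals of $B$. They have kinetic energy $O(k^{5/3}\lambda^{-2/3})$ and density $O(k/\lambda)$. By Proposition \ref{unif}, $k/\lambda$ has bounded moments, and so does the smeared change of density. The latter is supported in $4B$. Hence the kinetic energy, the short-range energy and the term linear in $\phi$ rise by $O(\lambda)$. The Coulomb self-energy of the change is $O(\lambda^{5/3})$.
\end{proof}

\begin{thebibliography}{99}\small
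\bibitem{A} G. Antinucci, Interacting fermions on the half-line: boundary counterterms and boundary corrections, arXiv:1701.05356.
\bibitem{AS} S. Armstrong and S. Serfaty, Local laws and rigidity for Coulomb gases at any temperature, \emph{Ann. Probab.} 49 (2021).
\bibitem{B} J. Bardeen, Theory of the work function II, \emph{Phys. Rev.} 49 (1936).
\bibitem{BLPS} N. Benedikter, S. Lill, M. Porta and B. Schlein, Upper bound on the correlation energy of a dense Fermi gas in the thermodynamic limit, arXiv:2610.25262.
\bibitem{BNPSS} N. Benedikter, P. T. Nam, M. Porta, B. Schlein and R. Seiringer, Correlation energy of a weakly interacting Fermi gas, \emph{Invent. Math.} 225 (2021).
\bibitem{C} T. Carvalho Corso, Two-term asymptotics of the exchange energy of the electron gas on symmetric polytopes in the high-density limit, arXiv:2303.14149.
\bibitem{CF} T. Carvalho Corso and G. Friesecke, Next-order correction to the Dirac exchange energy of the free electron gas in the thermodynamic limit and generalized gradient approximations, arXiv:2303.11370.
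\bibitem{CHN} M. R. Christiansen, C. Hainzl and P. T. Nam, The correlation energy of the electron gas in the mean-field regime, arXiv:2405.01386.
\bibitem{Cs} M. A. Csirik, Equality of the jellium and the uniform electron gas energies, arXiv:2610.20910.
\bibitem{FL} R. L. Frank and S. Larson, Riesz means asymptotics for Dirichlet and Neumann Laplacians on Lipschitz domains, arXiv:2407.11808.
\bibitem{FLLS} R. L. Frank, M. Lewin, E. H. Lieb and R. Seiringer, A positive density analogue of the Lieb--Thirring inequality, \emph{Duke Math. J.} 162 (2013).
\bibitem{G} G. P. Galdi, \emph{An Introduction to the Mathematical Theory of the Navier--Stokes Equations}, 2nd ed., Springer, 2011.
\bibitem{GS} G. M. Graf and J. P. Solovej, A correlation estimate with applications to quantum systems with Coulomb interactions, \emph{Rev. Math. Phys.} 6 (1994).
\bibitem{HLS} C. Hainzl, M. Lewin and J. P. Solovej, The thermodynamic limit of quantum Coulomb systems II, \emph{Adv. Math.} 221 (2009).
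\bibitem{HPR} C. Hainzl, M. Porta and F. Rexze, On the correlation energy of interacting fermionic systems in the mean-field regime, \emph{Comm. Math. Phys.} 374 (2020).
\bibitem{HJ} J. Harris and R. O. Jones, The surface energy of a bounded electron gas, \emph{J. Phys. F} 4 (1974).
\bibitem{Ho} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators III}, Springer, 1985.
\bibitem{LP} D. C. Langreth and J. P. Perdew, Exchange-correlation energy of a metallic surface: wave-vector analysis, \emph{Phys. Rev. B} 15 (1977).
\bibitem{LN} E. H. Lieb and H. Narnhofer, The thermodynamic limit for jellium, \emph{J. Stat. Phys.} 12 (1975).
\end{thebibliography}
\end{document}
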